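\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathbf{A}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dec}{Dec}

\title{Hardness of Deterministic Row Sampling in the\\ Offline, Online, and Sliding Window Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

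\begin{document}
\maketitle

\begin{abstract}
Random sampling reduces an $n\times d$ matrix $\A$ to $\poly(d/\eps)$ weighted rows that preserve $\norm{\A x}_p$ for every $x$. For $p=2$ this can be done deterministically in polynomial time. Braverman et al.\ (FOCS 2020) asked whether fast deterministic constructions also exist for $p=1$. We give a conditional negative answer that extends to many other uses of sampling.

Assume that random $k$-SAT formulas with polynomially many clauses have no short refutations when $k$ is large. We show that $\ell_p$-subspace embeddings with $\poly(d/\eps)$ rows can then be computed in deterministic polynomial time \emph{if and only if $p$ is an even integer}. For every other $p$, no such algorithm outputs a summary of any kind with $\poly(d/\eps)\cdot n^{1-\Omega(1)}$ bits, even if queries may take unlimited time. The same holds for $k$-means and $k$-median coresets, hypergraph cut sparsifiers, code sparsifiers, and $\eps$-approximations for halfspaces. These bounds apply to Las Vegas algorithms as well. They follow from an unconditional framework that turns two inputs with the same summary into a short refutation.

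In the online model a standard cryptographic assumption suffices: deterministic polynomial-time online $\ell_1$ row sampling would break Learning with Errors. In contrast, online coresets for low-rank approximation and for even $p$ can be constructed deterministically in polynomial time.
\end{abstract}

\section{Introduction}
Sampling is the most widely used way to shrink a large data set. One assigns an importance to each item, keeps a few items at random, and reweights them. The result, called a coreset or a sparsifier, answers exponentially many queries at once. This method gives subspace embeddings~\cite{CP15}, coresets for clustering~\cite{FL11}, sparsifiers for hypergraphs and codes~\cite{CKN20,KPS25}, and $\eps$-approximations for geometric ranges~\cite{VC71}.

A sample can be wrong, however, and there is no evident way to notice when it is. Deterministic constructions are therefore valuable. They never fail, and they remain correct when the input depends on their earlier outputs. The model result is that of Batson, Spielman, and Srivastava~\cite{BSS12}, who select $O(d/\eps^2)$ rows for spectral approximation in deterministic polynomial time. Beyond quadratic objectives, derandomization has generally come at an exponential price. The running time is exponential in the dimension for $\eps$-approximations~\cite{CM96}, and in the number of centers for high-dimensional clustering~\cite{CSS23}.

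The same difficulty arises in streams. Braverman, Drineas, Musco, Musco, Upadhyay, Woodruff, and Zhou~\cite{BDM20} obtained deterministic sliding window algorithms with nearly optimal space from \emph{online coresets}, which are accurate on every prefix of the input. For low-rank approximation and for $\ell_1$, their coresets come from existence proofs and are found by exhaustive search. They asked whether fast deterministic constructions exist for these two problems. Woodruff and Yasuda~\cite{WY23} later gave nearly optimal randomized online algorithms for all $p$. Reis and Rothvoss~\cite{RR26} proved that $O(d/\eps^2)$ rows suffice for $\ell_1$, by a construction that takes exponential time.

It is tempting to expect a positive answer because $\mathsf{P}=\mathsf{BPP}$ is widely believed. That belief applies to search problems whose solutions can be checked efficiently, and no efficient check is known here. We give evidence that the randomness is in fact necessary. We study the following problems.

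\paragraph{$\ell_p$-Subspace Embedding.}
Given $\A\in\mathbb{R}^{n\times d}$, find a matrix $\M$ with few rows such that $\norm{\M x}_p^p=(1\pm\eps)\norm{\A x}_p^p$ for all $x$. In \emph{row sampling}, $\M$ must consist of rescaled rows of $\A$. In the \emph{online model}, the weight of each row must be fixed when the row arrives.

\paragraph{Sketching.}
More generally, replace the input by a short bit string from which the cost of every query can be recovered approximately. We place no restriction on the form of the string or on the time needed to decode it. A lower bound for sketching therefore covers embeddings, coresets, and the memory of streaming and sliding window algorithms.

\subsection{Our Contributions}
If $\mathsf{P}=\mathsf{NP}$, then $\ell_1$ coresets can be checked and found in polynomial time. Some assumption is thus needed. Our reductions are unconditional, and our impossibility results are conditional. The main assumption is the following.

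\begin{hypothesis}[Random $k$-SAT Has No Short Refutations]
\label{hyp:sat}
For every integer $C\ge2$ there is a $k$ for which the following is impossible. A polynomial-time verifier accepts proofs only for unsatisfiable formulas and, for all large $N$, accepts some proof for at least half of the $k$-CNF formulas with $N$ variables and $N^C$ clauses.
\end{hypothesis}

This is the nondeterministic form of the random $k$-SAT assumption of Daniely and Shalev-Shwartz~\cite{DS16}, which extends Feige's hypothesis~\cite{Fei02}. Its analogue for $3$-SAT with $\Delta N$ clauses, for every constant $\Delta$, is known as the nondeterministic Feige hypothesis~\cite{HS17,PS19}. The best known short refutations use about $N^{7/5}$ clauses for $k=3$~\cite{FKO06} and more than $N^{(k-1)/2}$ clauses in general~\cite{GKM22}. Hypothesis~\ref{hyp:sat} asks only that the exponent be unbounded in $k$. For constant-degree sum-of-squares proofs, it is a theorem~\cite{KMOW17}.

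\paragraph{A Dichotomy for Subspace Embeddings.}
Our main result identifies the values of $p$ for which sampling can be derandomized.

\begin{theorem}[Deterministic $\ell_p$-Subspace Embeddings]
\label{thm:main}
Assume Hypothesis~\ref{hyp:sat} and fix $p>0$.
\begin{enumerate}
\item If $p$ is not an even integer, then for every $C\ge1$ there is a constant $\eps>0$ such that no deterministic or Las Vegas polynomial-time algorithm computes an $\eps$-sketch for $\norm{\A x}_p^p$ with $O(d^Cn^{1-1/C})$ bits.
\item Consequently, $\ell_p$-subspace embeddings with $\poly(d/\eps)$ rows can be computed in deterministic polynomial time if and only if $p$ is an even integer.
\end{enumerate}
(See Section~\ref{sec:lp}.)
\end{theorem}

The hard inputs have small integer entries, so their condition numbers satisfy $\log\kappa=O(d\log(nd))$. The theorem therefore also rules out sizes that depend polynomially on $\log n$ and $\log\kappa$, as those in~\cite{BDM20} do. In particular, their deterministic $\ell_1$ sliding window algorithm has no polynomial-time counterpart.

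For nearly linear size, we need only $3$-SAT, and we obtain an explicit distortion.

\begin{theorem}[Distortion Below Two]
\label{thm:intro:two}
Suppose a deterministic polynomial-time algorithm selects $r(d)\ge d$ weighted rows that preserve $\norm{\A x}_1$ with a constant distortion $D<2$. Then random $3$-CNF formulas with $\Delta\cdot r(N+1)$ clauses have polynomial-size refutations, for some constant $\Delta$. (See Theorem~\ref{thm:two}.)
\end{theorem}

Thus a deterministic polynomial-time version of~\cite{RR26} would refute the nondeterministic Feige hypothesis, and any bound $r(d)=o(d^{7/5})$ would improve on~\cite{FKO06}. A recent preprint~\cite{CDFS26} announces deterministic polynomial-time $\ell_p$ coresets of optimal size. We have not verified that claim. At $p=1$ it would have these consequences and would also refute Hypothesis~\ref{hyp:sat}.

\paragraph{Coresets Beyond Linear Algebra.}
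The argument uses very little about norms.

\begin{theorem}[Clustering, Hypergraphs, Codes, and Halfspaces]
\label{thm:others}
Under Hypothesis~\ref{hyp:sat}, part 1 of Theorem~\ref{thm:main} also holds for the Euclidean $k$-means and $k$-median costs with at most $d$ centers in $\mathbb{R}^d$, for cuts in hypergraphs on $d$ vertices, for codeword weights in binary linear codes of dimension at most $d$, and for halfspace counts in $\mathbb{R}^d$ with additive error $\eps n$. (See Section~\ref{sec:others}.)
\end{theorem}

Each of these problems has a randomized polynomial-time algorithm that keeps $\poly(d/\eps)$ items.

\paragraph{The Online Model.}
When decisions are irrevocable, we can replace Hypothesis~\ref{hyp:sat} with a standard assumption about ordinary algorithms.

\begin{theorem}[Online $\ell_1$ Row Sampling]
\label{thm:intro:online}
Suppose that, for some constant $C$, a deterministic online algorithm for $\ell_1$ row sampling runs in time $\poly(n,d,1/\eps)$ and keeps at most $(d/\eps)^Cn^{1-1/C}$ rows. Then the decision versions of Learning Parity with Noise and of Learning with Errors (LWE) with polynomial modulus can be solved in randomized polynomial time. (See Theorem~\ref{thm:online}.)
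\end{theorem}

By Regev's reduction~\cite{Reg09}, such an algorithm would give a quantum polynomial-time approximation, within a polynomial factor, to the length of the shortest vector in any lattice.

Finally, the low-rank half of the question of~\cite{BDM20} has a positive answer (Theorem~\ref{thm:pcp}). That proof uses standard tools, and we include it to complete the answer. Figure~\ref{fig:results} summarizes our results.

\begin{figure}[!htb]
\centering
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}\hline
Task & Deterministic polynomial time & Assumption\\\hline\hline
$\ell_p$ sketches, $p$ not even & No (Theorem~\ref{thm:main}) & Hypothesis~\ref{hyp:sat}\\\hline
$O(d)$ rows for $\ell_1$, distortion $<2$ & No (Theorem~\ref{thm:two}) & Nondeterministic Feige\\\hline
Clustering, hypergraphs, codes, halfspaces & No (Theorem~\ref{thm:others}) & Hypothesis~\ref{hyp:sat}\\\hline
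Online $\ell_1$ row sampling & No (Theorem~\ref{thm:online}) & LWE\\\hline
Online coresets, low rank or even $p$ & Yes (Theorem~\ref{thm:pcp}) & None\\\hline
\end{tabular}
\caption{Except in the second row, ``No'' excludes every size of the form $\poly(d/\eps)\cdot n^{1-\Omega(1)}$.}
\label{fig:results}
\end{figure}

\subsection{Overview of Our Techniques}
An ordinary $\mathsf{NP}$-hardness reduction is unlikely to work, since one could run it with the randomized algorithm. We need a feature that only error-free algorithms have: \emph{each of their runs is a proof}. If such an algorithm gives the same sketch to two inputs, then the inputs agree approximately on every query. This remains true when a prover has searched through exponentially many pairs to find them.

Ilango, Li, and Williams~\cite{ILW23} used this feature to rule out deterministic algorithms for range avoidance, assuming subexponentially secure obfuscation and $\mathsf{NP}\ne\mathsf{coNP}$. Chen and Li~\cite{CL24} and Ren, Wang, and Zhong~\cite{RWZ26} obtained further hardness for range avoidance and remote point problems from assumptions against nondeterministic adversaries, in the spirit of Rudich~\cite{Rud97}. These are the closest earlier results we know. Deriving short proofs from compression is also the basis of kernelization lower bounds~\cite{FS11,DvM14}. Those concern exact problems, whereas our problems can be compressed by sampling.

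\paragraph{Collisions as Refutations.}
Fix the left-hand sides of $m$ parity equations, and let $y\in\{\pm1\}^m$ be the right-hand sides. We encode the system as an input $A_y$ whose cost at a query $x_z$ records how many equations the assignment $z$ satisfies. A sketch with $o(m)$ bits colors the cube $\{\pm1\}^m$ with $2^{o(m)}$ colors. By concentration of measure, almost every $y$ shares its color with a point $y'$ close to $-y$. This is the pigeonhole step in Beck's partial coloring method~\cite{Bec81}.

Since the sketches agree, every assignment satisfies about as many equations of $y$ as of $y'$. Since $y'$ is close to $-y$, the two counts add up to about $m$. So every assignment satisfies about half of the equations, and $y'$ is a short proof of this fact. The Fourier expansion of a clause then converts such proofs into refutations of $k$-SAT, as in~\cite{Fei02,AOW15}.

The encoding uses only $O(N)$ dimensions for $N$ variables, whatever the number of variables in each equation. For $\ell_p$, it needs finite differences of $|t|^p$ of every order that are not identically zero. This fails exactly when $p$ is even. A related Fourier property underlies the subspace sketch lower bounds of Li, Wang, and Woodruff~\cite{LWW21}.

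\paragraph{Online Algorithms as Predictors.}
We can compute what a deterministic online algorithm would do with a row before we present it. Given labeled rows, we present a row only when the sign of its weight error would match its label. If a hidden direction explains the labels, then these errors accumulate in that direction. The algorithm can prevent this only by making decisions that correlate with the labels, and that correlation breaks LWE.

\subsection{Organization and Open Questions}
Section~\ref{sec:framework} develops the collision framework. Section~\ref{sec:lp} applies it to subspace embeddings, and Section~\ref{sec:others} to other coresets. Section~\ref{sec:online} treats the online model. Section~\ref{sec:positive} gives the deterministic constructions.

We do not know how to base Theorem~\ref{thm:main} on a worst-case assumption such as $\mathsf{NP}\ne\mathsf{coNP}$. Also, our $\eps$ decreases as $C$ grows. It remains open whether $d^{f(\eps)}$ rows can be found deterministically for $\ell_1$, or even $\poly(d)$ rows with a large constant distortion. Our results concern algorithms that handle every input, and say nothing about explicit embeddings of a particular space such as $\ell_2^d$.

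\subsection{Preliminaries}
We write $[n]=\{1,\ldots,n\}$ and use $\dist$ for Hamming distance. Throughout, $d\ge2$ and $0<\eps\le\frac12$. In a random $k$-CNF formula, each clause independently receives $k$ distinct uniformly random variables and $k$ uniformly random signs. The value $+1$ means true.

A \emph{sum problem} specifies, for each $d$, a set of items described by $\poly(d)$ bits, a set of queries, and a loss $0\le\ell(a,x)\le\poly(d)$. For a list $A$ of $|A|$ items, let $\cost(A,x)=\sum_{a\in A}\ell(a,x)$. In the \emph{$\ell_p$ problem}, the items are rows in $\{-d,\ldots,d\}^d$, the queries are vectors in $\{-1,0,1\}^d$, and $\ell(a,x)=|\ip{a,x}|^p$. Restricting the items and queries only strengthens a lower bound.

\begin{definition}[Sketch]
\label{def:sketch}
Fix a decoder $\Dec$, which is an arbitrary function that may depend on $d$ and $\eps$. A string $h$ is an \emph{$\eps$-sketch} of $A$ if, for every query $x$,
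\[|\Dec(h,x)-\cost(A,x)|\le\eps\,(\cost(A,x)+|A|).\]
\end{definition}

\begin{definition}[Errorless Algorithm]
An \emph{errorless sketching algorithm} is a nondeterministic machine, with a fixed decoder, such that on every input at least one run produces an output, and every output is an $\eps$-sketch of the input. It is \emph{efficient} if, for some constant $C$ and all lists of at most $n$ items, it runs in time $\poly(n,d,1/\eps)$ and outputs at most $(d/\eps)^Cn^{1-1/C}$ bits.
\end{definition}

Deterministic algorithms are errorless. So are Las Vegas algorithms, after we cut off long runs.

Definition~\ref{def:sketch} covers the usual summaries, up to a constant factor in $\eps$. A weighted subset of $r$ items that is written in polynomial time takes $r\cdot\poly(d,\log(n/\eps))$ bits once its weights are rounded to powers of $1+\eps$. An arbitrary $\ell_p$-subspace embedding $\M$ with $r$ rows has entries at most $\poly(nd)$, as the queries $e_j$ show. Rounding them to $O_p(\log(ndr/\eps))$ bits changes the cost of each query by at most $\eps$.

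\section{A Collision Framework for Errorless Sketches}
\label{sec:framework}
In this section, we show that an errorless sketch certifies that random signs are balanced. We begin with a consequence of concentration on the cube, which is a weak form of Kleitman's diameter theorem~\cite{Kle66}.

\begin{lemma}[Nearly Antipodal Collisions]
\label{lem:antipodal}
Let $h$ be a function on $\{\pm1\}^m$ that takes at most $K$ values, and let $0<\eta<1$. For all but a $Ke^{-\eta^2m/2}$ fraction of the points $y$, there is a $y'$ with $h(y')=h(y)$ and $\dist(y',-y)\le\eta m$.
\end{lemma}
\begin{proof}
Fix a value of $h$, and let $B$ be the set of points with that value for which no such $y'$ exists. Suppose $B$ is nonempty. The function $f(y)=\dist(y,B)$ is zero on $B$ and exceeds $\eta m$ on $-B$. Hence $f\le\E f-\eta m/2$ on $B$, or $f\ge\E f+\eta m/2$ on $-B$. Changing one coordinate changes $f$ by at most one. By McDiarmid's inequality, each of these deviations has probability at most $e^{-\eta^2m/2}$. Since $B$ and $-B$ have the same size, $B$ has measure at most $e^{-\eta^2m/2}$. Summing over the values of $h$ proves the lemma.
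\end{proof}

\begin{definition}[Gadget]
Let $Z$ be a set with a query $x_z$ for each $z\in Z$, and let $\alpha,\beta>0$. An \emph{$(\alpha,\beta)$-gadget} for a function $f:Z\to[-1,1]$ is a pair of lists $G^+,G^-$ such that for all $z\in Z$,
\[\cost(G^+,x_z)-\cost(G^-,x_z)=\beta f(z)\qquad\text{and}\qquad\cost(G^\pm,x_z)+|G^\pm|\le\alpha.\]
\end{definition}

Suppose we have $(\alpha,\beta)$-gadgets $G_i^\pm$ for $f_1,\ldots,f_m$, all using the same queries. For $y\in\{\pm1\}^m$, let $A_y$ be the concatenation of the lists $G_i^{y_i}$, and let
\[v_y(z)=\frac1m\sum_{i=1}^my_if_i(z).\]
Algorithm~\ref{alg:verify} checks a proof that $v_y$ is small everywhere. It never calls the decoder.

\begin{algorithm}[!htb]
\caption{Collision verifier}
\label{alg:verify}
\begin{algorithmic}[1]
\Require Gadgets $G_i^\pm$, signs $y$, and parameters $\eps,\eta$. The proof consists of a vector $y'\in\{\pm1\}^m$ and the choices made in two runs of the sketching algorithm.
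\State Reject if $\dist(y',-y)>\eta m$.
\State Carry out the two runs, on $A_y$ and on $A_{y'}$, with accuracy $\eps$.
\State Accept if and only if both runs produce an output and the outputs are equal.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Sketches Give Certificates]
\label{thm:framework}
Suppose an errorless algorithm outputs at most $s$ bits on each $A_y$.
\begin{enumerate}
\item If Algorithm~\ref{alg:verify} accepts a proof for $y$, then $|v_y(z)|\le\eta+2\eps\alpha/\beta$ for all $z\in Z$.
\item It accepts some proof for all but a $2^{s+1}e^{-\eta^2m/2}$ fraction of the vectors $y$.
\end{enumerate}
\end{theorem}
\begin{proof}
If the verifier accepts, then one string is a sketch of both $A_y$ and $A_{y'}$. Its decoded value at $x_z$ is within $\eps\alpha m$ of both costs. Therefore
\[\beta\,\Big|\sum_{i:\,y_i'\ne y_i}y_if_i(z)\Big|=|\cost(A_y,x_z)-\cost(A_{y'},x_z)|\le2\eps\alpha m.\]
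The sum omits at most $\eta m$ terms, each of absolute value at most one. This proves the first part. For the second part, let $h(y)$ be any one output of the algorithm on $A_y$ and apply Lemma~\ref{lem:antipodal} with $K=2^{s+1}$.
\end{proof}

Theorem~\ref{thm:framework} has a converse. Ruling out errorless algorithms is therefore equivalent to proving that certain random statements lack short proofs.

\begin{theorem}[Characterization of Errorless Sketching]
\label{thm:equiv}
For every sum problem, the following are equivalent.
\begin{enumerate}
\item There is an efficient errorless sketching algorithm.
\item There are a constant $C$ and a $\poly(m,d,1/\gamma)$-time verifier that accepts only true claims of the form
\[\Big|\sum_{i=1}^my_i\,\ell(a_i,x)\Big|\le\gamma m\quad\text{for all queries }x,\]
such that for all $0<\gamma\le\frac12$ and every list of $m\ge(d/\gamma)^C$ items, at least half of the vectors $y\in\{\pm1\}^m$ have an accepted proof.
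\end{enumerate}
\end{theorem}
\begin{proof}
Assume the first statement, and let $L\ge1$ be a $\poly(d)$ bound on the loss. The list $(a_i)$ and the empty list form an $(L+1,L)$-gadget for $f_i=\ell(a_i,\cdot)/L$. Apply Theorem~\ref{thm:framework} with $\eta=\gamma/(2L)$ and $\eps=\gamma/(4L+4)$. An accepted proof implies the claim. Since $s=\poly(d/\gamma)\cdot m^{1-\Omega(1)}$, at least half of the vectors have a proof once $m$ exceeds a suitable polynomial in $d/\gamma$.

Now assume the second statement. Given $n$ items, set $\gamma=\eps/(1+\lceil\log_2n\rceil)$. While at least $(d/\gamma)^C$ items remain, guess signs and a proof, check the proof, keep the smaller sign class, and double the common weight. The total weight never exceeds $n$, so each round changes every cost by at most $\gamma n$. There are at most $1+\log_2n$ rounds. The final list and its weight form an $\eps$-sketch with $\poly(d,1/\eps,\log n)$ bits.
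\end{proof}

\subsection{From Parities to $k$-SAT}
\begin{definition}[Expressing Parities]
A sum problem \emph{expresses parities} if for every $j\ge1$ there are constants $\alpha_j,\beta_j>0$ with the following property. For all large $N$, there are queries $x_z$, indexed by $z\in\{\pm1\}^N$ and with parameter $d\le2N+1$, such that each product $z_{i_1}\cdots z_{i_j}$ of distinct variables has an $(\alpha_j,\beta_j)$-gadget computable in time $\poly(N)$.
\end{definition}

\begin{theorem}[Sketches Refute Random $k$-SAT]
\label{thm:sat}
Consider a sum problem that expresses parities, and integers $C\ge1$ and $k\ge3$. There is an $\eps>0$, depending only on the problem and $k$, with the following property. If a polynomial-time errorless algorithm computes $\eps$-sketches with $O(d^Cn^{1-1/C})$ bits, then a sound polynomial-time verifier accepts refutations for a $1-o(1)$ fraction of the $k$-CNF formulas with $N$ variables and $m=N^{C^2+1}$ clauses.
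\end{theorem}
\begin{proof}
Let the $l$th literal of clause $i$ be $\sigma_{i,l}\,z_{e(i,l)}$. For $J\subseteq[k]$, define
\[v_J(z)=\frac1m\sum_{i=1}^m\prod_{l\in J}\sigma_{i,l}\,z_{e(i,l)}.\]
The fraction of clauses falsified by $z$ is
\begin{equation}
\label{eq:fourier}
\frac1m\sum_{i=1}^m\prod_{l=1}^k\frac{1-\sigma_{i,l}\,z_{e(i,l)}}2=2^{-k}\Big(1+\sum_{J\ne\emptyset}(-1)^{|J|}v_J(z)\Big).
\end{equation}
For nonempty $J$, the function $v_J$ has the form $v_y$, with $y_i=\prod_{l\in J}\sigma_{i,l}$ and $f_i(z)=\prod_{l\in J}z_{e(i,l)}$. Set $\eta=2^{-k-1}$ and choose a positive rational $\eps\le2^{-k-2}\min_{j\le k}\beta_j/\alpha_j$. A refutation consists of one proof accepted by Algorithm~\ref{alg:verify} for each nonempty $J$.

If a refutation exists, then Theorem~\ref{thm:framework} gives $|v_J(z)|\le2^{-k}$ for all $z$ and all nonempty $J$. The right side of~\eqref{eq:fourier} is then at least $4^{-k}$, so the formula is unsatisfiable.

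To see that refutations usually exist, condition on the variables $e(i,l)$. For each nonempty $J$, the vector $y$ is uniform. The lists $A_y$ have $O(m)$ items, so their sketches have length
\[s=O(N^Cm^{1-1/C})=O(mN^{-1/C})=o(m).\]
By Theorem~\ref{thm:framework} and a union bound over $J$, a refutation exists with probability at least $1-2^{k+s+1}e^{-\eta^2m/2}=1-o(1)$.
\end{proof}

The verifier runs the sketching algorithm only $O(2^k)$ times. Hence if Hypothesis~\ref{hyp:sat} holds against verifiers with running time $\exp(N^c)$ for a fixed $c>0$, then our lower bounds hold against time $\exp(d^{c'})$ for every $c'<c$.

\section{$\ell_p$-Subspace Embeddings}
\label{sec:lp}
In this section, we build gadgets from rows of a matrix. We index coordinates by $0,1,\ldots,N$, so that $d=N+1$. Unless stated otherwise, the queries are $x_z=(1,z)$.

\begin{lemma}[Parity Gadgets for $\ell_p$]
\label{lem:lp}
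If $p>0$ is not an even integer, then the $\ell_p$ problem expresses parities.
\end{lemma}
\begin{proof}
Fix $j$. For an integer $\theta$, let
\[b(\theta)=\sum_{\tau\in\{\pm1\}^j}\tau_1\cdots\tau_j\,|\theta+\tau_1+\cdots+\tau_j|^p.\]
This is a $j$th finite difference of $|t|^p$ with step two. If it vanished for every $\theta$, then $|t|^p$ would agree with a polynomial on the even integers. Growth at infinity would force $p$ to be an integer, the positive arguments would force the polynomial to be $t^p$, and the negative arguments would force $p$ to be even. So we can fix a $\theta$ with $b(\theta)\ne0$. It depends only on $j$ and $p$, so $|\theta|\le d$ for large $N$.

For distinct variables $i_1,\ldots,i_j$, let $G^\pm$ consist of the rows
\[\theta e_0+\sigma_1e_{i_1}+\cdots+\sigma_je_{i_j},\qquad\sigma\in\{\pm1\}^j,\quad\sigma_1\cdots\sigma_j=\pm1.\]
Substituting $\tau_l=\sigma_lz_{i_l}$ gives
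\[\cost(G^+,x_z)-\cost(G^-,x_z)=b(\theta)\,z_{i_1}\cdots z_{i_j}.\]
If $b(\theta)<0$, exchange the two lists. We obtain a gadget with $\beta_j=|b(\theta)|$ and $\alpha_j=2^{j-1}(1+(|\theta|+j)^p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $C$ is an integer. Let $k$ be given by Hypothesis~\ref{hyp:sat} for the exponent $C^2+1$. Lemma~\ref{lem:lp} and Theorem~\ref{thm:sat} then prove part 1. An embedding with $\poly(d/\eps)$ rows gives a sketch with $\poly(d/\eps)\log n$ bits, which proves one direction of part 2.

The other direction is known~\cite{Sch11}. For even $p$ we have $|\ip{a,x}|^p=\ip{a^{\otimes p/2},x^{\otimes p/2}}^2$. The algorithm of~\cite{BSS12}, applied to the rows $a^{\otimes p/2}$, selects $O(d^{p/2}/\eps^2)$ of them.
\end{proof}

\paragraph{Dependence on the Accuracy.}
For $p=1$ and even $j$, we can take $\theta=0$. The costs of $G^+$ and $G^-$ add up to $j\binom j{j/2}$. They differ by $\beta_j=4\binom{j-2}{j/2-1}$, which is a $1/(j-1)$ fraction of their sum. The larger cost is thus $j\beta_j/2\ge2^{j-1}$, and we may take $\alpha_j=j\beta_j$. Let $j\le1/(4\eps)$ and $\eta=1/10$. By Theorem~\ref{thm:framework}, an $s$-bit errorless sketch certifies, for a random system of $\Theta(s)$ parity equations of arity $j$, that no assignment satisfies more than $4/5$ of them. If such certificates require $N^{\Omega(j)}$ equations, as the known ones do, then errorless polynomial-time $\ell_1$ sketches require $d^{\Omega(1/\eps)}$ bits.

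\subsection{Streams and Sliding Windows}
\begin{corollary}[Sliding Windows and Regression]
\label{cor:stream}
Assume Hypothesis~\ref{hyp:sat}. No deterministic one-pass algorithm with running time $\poly(n,d,1/\eps)$ does either of the following.
\begin{enumerate}
\item Maintain an $\ell_p$-subspace embedding of a sliding window of $W$ rows in $\poly(d/\eps)\cdot W^{1-\Omega(1)}$ bits, where $p$ is not an even integer.
\item Approximate $\min_x\norm{\A x-b}_1$ within a factor $1\pm\eps$ in $\poly(d/\eps)\cdot n^{1-\Omega(1)}$ bits.
\end{enumerate}
\end{corollary}
\begin{proof}
In both cases we show that the memory, together with $n$, is a sketch, which contradicts Theorem~\ref{thm:main}. For the first task, take $W=n$. For the second, insert the rows of $\A$ with right-hand side zero. To decode a query $x^*$, continue the stream with $dn$ copies of the equation $x_j=x_j^*$ for every $j$. Each column of $\A$ has $\ell_1$ norm at most $dn$, so
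\[\min_x\big(\norm{\A x}_1+dn\norm{x-x^*}_1\big)=\norm{\A x^*}_1.\]
The extended stream has $n(1+d^2)$ rows, so the bound on the memory keeps its form.
\end{proof}

\subsection{Distortion Below Two}
We now prove Theorem~\ref{thm:intro:two}. We count weighted subsets directly, which avoids losing a logarithmic factor in the number of clauses.

\begin{theorem}[Row Sampling Refutes Random $3$-SAT]
\label{thm:two}
Let $1\le D<2$, and let $d\le r(d)\le\poly(d)$ be computable in time $\poly(d)$. Suppose a deterministic polynomial-time algorithm, given $\A$ with rows $a_i$, outputs weights $w_i\ge0$, at most $r(d)$ of them nonzero, such that
\[\norm{\A x}_1\le\sum_iw_i|\ip{a_i,x}|\le D\norm{\A x}_1\qquad\text{for all }x.\]
Then for a constant $\Delta$ depending only on $D$, a sound polynomial-time verifier accepts refutations for a $1-o(1)$ fraction of the $3$-CNF formulas with $N$ variables and $m=\Delta\cdot r(N+1)$ clauses.
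\end{theorem}
\begin{proof}
We may assume that $D$ is rational. Let $r=r(N+1)$ and $\eta=(2-D)/4$. Define $v_J$ as in the proof of Theorem~\ref{thm:sat}, and let $y_i$ be the product of the three signs in clause $i$, so that $v_{[3]}=v_y$.

For each clause, take the eight rows $e_0+\sigma_1e_{i_1}+\sigma_2e_{i_2}+\sigma_3e_{i_3}$ on its variables, and let $G_i^b$ contain the four with $\sigma_1\sigma_2\sigma_3=b$. Their losses at $x_z$ are $4,0,0,0$ if $z_{i_1}z_{i_2}z_{i_3}=b$, and $2,2,2,2$ otherwise. Hence
\[\cost(A_y,x_z)=m\,(6-2v_y(z)).\]

Run the algorithm on $A_y$ and round every weight down to a multiple of $\eta m/r$. Let $h(y)$ be the result, viewed as a vector indexed by the $8m$ pairs $(i,\sigma)$. Rounding lowers the weighted cost of each $x_z$ by at most $4\eta m$. The query $e_0$ shows that the total weight is at most $8m$. Thus $h(y)$ distributes at most $L=\lfloor8r/\eta\rfloor$ units among $8m$ positions. The number of possible values is at most
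\[\binom{8m+L}{L}\le\exp\Big(O\Big(\frac{m\log\Delta}{\eta\Delta}\Big)\Big)\le e^{\eta^2m/4}\]
for large $\Delta$. By Lemma~\ref{lem:antipodal}, with probability $1-o(1)$ there is a $y'$ with $h(y')=h(y)$ and $\dist(y',-y)\le\eta m$. The refutation consists of this $y'$, and the verifier checks both conditions. They imply $v_{y'}(z)\le-v_y(z)+2\eta$ and $\cost(A_{y'},x_z)\le D\cost(A_y,x_z)+4\eta m$. Therefore $6+2v_y(z)-8\eta\le D(6-2v_y(z))$, that is,
\begin{equation}
\label{eq:cubic}
v_{[3]}(z)\le\frac{2D-1}{D+1}<1-\eta\qquad\text{for all }z.
\end{equation}

We finish with Feige's XOR principle~\cite{Fei02}. For $|J|\in\{1,2\}$, collect the coefficients of $mv_J$ in a matrix $B_J$ of size $N\times1$ or $N\times N$. Then $m|v_J(z)|$ is at most the maximum of $u^\top B_Ju'$ over sign vectors $u,u'$. By Hoeffding's inequality, this maximum is at most $2\sqrt{Nm}$ except with probability $4^Ne^{-2N}$. By Grothendieck's inequality, semidefinite programming computes an upper bound on the maximum that is tight within a factor of two~\cite{AN06}. For large $\Delta$, the verifier can therefore check that $|v_J|\le\eta/6$ for all six such sets $J$, and the check passes with probability $1-o(1)$. When it passes, \eqref{eq:fourier} shows that a satisfying assignment would have $v_{[3]}(z)\ge1-\eta$. This contradicts~\eqref{eq:cubic}.
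\end{proof}

\subsection{Dense Parities}
For $\ell_1$, hardness also follows from an assumption about linear codes. We use the following identity here and in Section~\ref{sec:online}.

\begin{lemma}[Interpolation by Absolute Values]
\label{lem:interp}
Let $\psi:\mathbb{Z}\to[-1,1]$ vanish outside $[-H,H]$, and let $c_\theta=\frac12(\psi(\theta+1)-2\psi(\theta)+\psi(\theta-1))$. Then $\sum_\theta|c_\theta|\le2(2H+1)$, and for every integer $t$,
\[\psi(t)=\sum_{|\theta|\le H+1}c_\theta\,|t-\theta|.\]
\end{lemma}
\begin{proof}
The first claim is the triangle inequality. For the second, collect the terms that contain $\psi(\theta)$. Its coefficient is $\frac12(|t-\theta+1|-2|t-\theta|+|t-\theta-1|)$, which is one if $\theta=t$ and zero otherwise.
\end{proof}

\begin{corollary}[Certifying Distance from a Code]
\label{cor:codes}
Suppose the $\ell_1$ problem has an efficient errorless sketching algorithm. Then there are a constant $C'$ and a sound polynomial-time verifier with the following property. For every binary linear code of dimension $N$ and length $m=N^{C'}$, a $1-o(1)$ fraction of all words have an accepted proof that their distance from the code is at least $(\frac12-\frac1N)m$.
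\end{corollary}
\begin{proof}
Let coordinate $i$ of the codeword for $u\in\{0,1\}^N$ be $\ip{g_i,u}\bmod2$, where $g_i\in\{0,1\}^N$. Apply Lemma~\ref{lem:interp} to $\psi(t)=(-1)^t$ on $[-N,N]$. For each $\theta$, put $2|c_\theta|$ copies of the row $(-\theta,g_i)$ into $G_i^+$ or $G_i^-$, according to the sign of $c_\theta$. With the queries $(1,u)$, this is an $(O(N^2),2)$-gadget for $(-1)^{\ip{g_i,u}}$. Apply Theorem~\ref{thm:framework} with $\eta=1/N$ and a small $\eps=\Theta(N^{-3})$. An accepted proof shows that $|v_y|\le2/N$, which gives the distance bound. The sketch length is $\poly(N)\cdot m^{1-\Omega(1)}$, which is $o(\eta^2m)$ for large $C'$.
\end{proof}

\section{Coresets Beyond Linear Algebra}
\label{sec:others}
In this section, we apply the same framework to the problems in Theorem~\ref{thm:others}. In each of them, the items are vectors in $\{0,1\}^d$. For clustering, we allow only standard basis vectors as centers.

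\begin{proof}[Proof of Theorem~\ref{thm:others}]
By Theorem~\ref{thm:sat}, it suffices to show that each problem expresses parities.

Suppose that each clause on $j$ variables can be represented by an item whose loss at $x_z$ is $u_0$ if $z$ falsifies the clause and $u_1\ne u_0$ otherwise, where $u_0$ and $u_1$ depend only on $j$. Divide the $2^j$ clauses on $z_{i_1},\ldots,z_{i_j}$ into two lists according to the product of their signs. Exactly one clause is falsified, and the product of its signs is $(-1)^jz_{i_1}\cdots z_{i_j}$. In a suitable order, the two lists form a gadget with $\beta_j=|u_0-u_1|$.

To represent clauses, we use one coordinate for each of the $2N$ literals. Let $T_z$ be the set of literals that are true under $z$.

\emph{Clustering.} Represent a clause by the indicator vector of its literals. The query consists of the $N$ centers $e_l$ with $l\in T_z$. The squared distance to the nearest center is $j-1$ if the clause is satisfied and $j+1$ otherwise. This handles both the means and the median objective.

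\emph{Hypergraph cuts.} Add one extra vertex. Represent a clause by the hyperedge consisting of its literals and the extra vertex. The set $T_z$ cuts this hyperedge exactly when the clause is satisfied.

\emph{Halfspaces.} The indicator vector $a$ of a clause lies in the halfspace $\sum_{l\in T_z}a_l\ge1$ exactly when the clause is satisfied.

\emph{Codes.} Here the items are rows of a generator matrix, the loss is $\ip{a,x}\bmod2$, and we give the gadget directly. Let $x_z$ have coordinate $0$ equal to one and coordinate $i$ equal to $(1-z_i)/2$. Take $G^+=(e_0+e_{i_1}+\cdots+e_{i_j})$ and $G^-=(e_{i_1}+\cdots+e_{i_j})$. The first cost minus the second is $z_{i_1}\cdots z_{i_j}$.
\end{proof}

\section{Deterministic Row Sampling in the Online Model}
\label{sec:online}
In this section, we prove Theorem~\ref{thm:intro:online}. An online algorithm is given $d$, $\eps$, and an upper bound $n$ on the length of the stream. It assigns a permanent weight $w_i\ge0$ to each row $a_i\in\{-d,\ldots,d\}^d$ on arrival. On every prefix it must satisfy
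\begin{equation}
\label{eq:online}
\Big|\sum_i(w_i-1)|\ip{a_i,x}|\Big|\le\eps\sum_i|\ip{a_i,x}|\qquad\text{for all }x\in\mathbb{R}^d.
\end{equation}
We do not restrict its memory.

In the decision version of LWE with dimension $N$, modulus $q$, and noise distribution $\chi$ on $\mathbb{Z}_q$, we can draw independent samples $(u,b)\in\mathbb{Z}_q^N\times\mathbb{Z}_q$. In the \emph{null case} they are uniform. In the \emph{planted case}, $u$ is uniform and $b=\ip{u,s}+e$, where $s$ is a fixed secret and $e\sim\chi$. The task is to tell the cases apart. Learning Parity with Noise is the case $q=2$.

\begin{theorem}[Online Row Sampling Breaks LWE]
\label{thm:online}
Suppose a deterministic online algorithm satisfies~\eqref{eq:online}, runs in time $\poly(n,d,1/\eps)$, and assigns at most $(d/\eps)^Cn^{1-1/C}$ nonzero weights. Let $2\le q\le\poly(N)$, and let $\chi$ have total variation distance at least $1/\poly(N)$ from uniform. Then a randomized $\poly(N)$-time algorithm solves decision LWE with probability at least $2/3$, for every secret.
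\end{theorem}
\begin{proof}
Let $\rho=1/\poly(N)$ be a lower bound on the square of the total variation distance. Set
\[d=\max(N+2,q),\qquad H=Nq^2,\qquad\eps=\frac{\rho}{200H^2},\qquad n=\Big\lceil\big(32(d/\eps)^C/\rho\big)^C\Big\rceil.\]
Then $n=\poly(N)$, and the algorithm keeps at most $\rho n/32$ rows.

We generate a \emph{labeled row} $(a,y)$ as follows. Choose $y\in\{\pm1\}$ uniformly. If $y=1$, draw $(u,b)$ from the given source. If $y=-1$, draw it uniformly. Represent residues by $0,\ldots,q-1$, and let $a=(u,b,1)$, padded with zeros. Algorithm~\ref{alg:online} uses labeled rows to compute a statistic $Z$.

\begin{algorithm}[!htb]
\caption{A statistic that distinguishes the null and planted cases}
\label{alg:online}
\begin{algorithmic}[1]
\State Start the online algorithm on an empty stream.
\For{$i=1$ to $n$}
\State For any row $a$, let $w_i(a)$ be the weight it would receive if it arrived next.
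\State Let $g_i=w_i-1$ and $k_i=\mathbf{1}[w_i>0]$. Let $\sigma_i=1$ where $g_i\ge0$ and $\sigma_i=-1$ elsewhere.
\State Draw a fresh labeled row $(a_i,y_i)$.
\State $Z_i\gets y_i\,\big(g_i(a_i)+\sigma_i(a_i)k_i(a_i)\big)$
\If{$y_i=\sigma_i(a_i)$} append $a_i$ to the stream.
\EndIf
\EndFor
\State \Return $Z=Z_1+\cdots+Z_n$
\end{algorithmic}
\end{algorithm}

Since the online algorithm is deterministic, we can compute $w_i(a_i)$ by running a copy of it. Applying~\eqref{eq:online} to the constant coordinate shows that $w_i(a_i)\le2n$. Hence $|Z|\le n(2n+1)$. In the null case, $y_i$ is independent of $a_i$ and of the past, so $\E Z=0$.

Consider the planted case. Let $t(a)=b-\ip{u,s}$, computed over the integers, so that $|t(a)|\le H$. By Bayes' rule,
\[\psi(a):=\E[y\mid a]=\frac{\chi(t(a)\bmod q)-1/q}{\chi(t(a)\bmod q)+1/q}.\]
The quantity $\E|\psi|$ equals the total variation distance of $\chi$ from uniform, so $\E\psi^2\ge\rho$.

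Let $I_i=(1+y_i\sigma_i(a_i))/2$ indicate that $a_i$ is appended. For the query $x=(-s,1,-\theta)$, we have $|\ip{a,x}|=|t(a)-\theta|$. This is at most $2H+1$ when $|\theta|\le H+1$. Since $\psi(a)$ is a function of $t(a)$, Lemma~\ref{lem:interp} and~\eqref{eq:online} give
\[\Big|\sum_iI_i\,g_i(a_i)\psi(a_i)\Big|\le2(2H+1)^2\eps n\le0.09\rho n.\]
Adding the bound on the number of kept rows, we see that every execution satisfies
\begin{equation}
\label{eq:upper}
\sum_{i=1}^nI_i\,\big(g_i(a_i)\psi(a_i)+k_i(a_i)\big)\le\frac{\rho n}8.
\end{equation}

Now condition on the steps before $i$, which fixes the functions $g_i$, $\sigma_i$, and $k_i$. Using $\E[y\mid a]=\psi(a)$ and $\sigma_ig_i=|g_i|$, we obtain
\[2\,\E\big[I_i(g_i\psi+k_i)\big]=\E\big[y(g_i+\sigma_ik_i)\big]+\E\big[|g_i|\psi^2+k_i\big].\]
The first term on the right is $\E Z_i$. For every row, either $k_i=1$ or $|g_i|=1$. So the second term is at least $\E\psi^2\ge\rho$. Averaging over the past, summing over $i$, and applying~\eqref{eq:upper} gives $\E Z\le-3\rho n/4$.

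By Chebyshev's inequality, the average of $O(n^2/\rho^2)$ independent copies of $Z$ distinguishes the two cases with probability at least $2/3$.
\end{proof}

\section{Deterministic Online Coresets for Quadratic Objectives}
\label{sec:positive}
In this section, we answer the low-rank half of the question of~\cite{BDM20}. As in that work, the construction of an online coreset may read the whole input. We combine ridge leverage score sampling~\cite{CMM17} with matrix pessimistic estimators~\cite{WX08}.

Let $\A_t$ consist of the first $t$ rows $a_1,\ldots,a_t$ of $\A$, which we may assume are nonzero. Let $P_t$ project onto its top $k$ right singular vectors. Define
\[\lambda_t=\tfrac1k\norm{\A_t(I-P_t)}_F^2,\qquad G_t=\A_t^\top\A_t+\lambda_tI,\qquad\tau_t=a_tG_t^\dagger a_t^\top.\]
The $\tau_t$ are online ridge leverage scores. The analysis of~\cite{BDM20} bounds their sum by $k\polylog(n\kappa)$, where $\kappa$ is the condition number of the stream.

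\begin{theorem}[Online Coreset for Projection-Cost Preservation]
\label{thm:pcp}
A deterministic polynomial-time algorithm computes weights $w_i\ge0$, of which $O(\eps^{-2}\log(2nd)\sum_i\tau_i)$ are nonzero, such that for every $t$ and every rank $k$ orthogonal projection $P$,
\[\sum_{i\le t}w_i\norm{a_i(I-P)}_2^2=(1\pm6\eps)\norm{\A_t(I-P)}_F^2.\]
For $k=d$, the weights give a $(1\pm\eps)$ spectral approximation of every prefix.
\end{theorem}
\begin{proof}
For $i\le t$, define the block diagonal matrix
\[X_{t,i}=G_t^{\dagger/2}a_i^\top a_iG_t^{\dagger/2}\ \oplus\ \frac{\norm{a_i(I-P_t)}_2^2}{2k\lambda_t},\]
where the second block is zero if $\lambda_t=0$. Then $\sum_{i\le t}X_{t,i}\preceq I$. Since $\lambda_t$ is nondecreasing, $a_i^\top a_i\preceq\tau_iG_i\preceq\tau_iG_t$. On the range of $I-P_t$, the eigenvalues of $G_t$ are at most $2k\lambda_t$. Hence $\norm{X_{t,i}}_2\le\tau_i$.

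Let $R=\eps^2/(C\log(2nd))$ for a large constant $C$, and let $\theta=\eps/(2R)$. Let $p_i$ be $\min(1,\tau_i/R)$, rounded up to a power of two. Consider independent weights, with $w_i=1/p_i$ with probability $p_i$ and $w_i=0$ otherwise. The matrices $Y_{t,i}=(w_i-1)X_{t,i}$ have mean zero and satisfy $\norm{Y_{t,i}}_2\le R$ and $\E Y_{t,i}^2\preceq RX_{t,i}$. Thus $\log\E e^{\pm\theta Y_{t,i}}\preceq\theta^2RX_{t,i}$. After fixing $w_1,\ldots,w_j$, define
\begin{align*}
\Phi_j={}&e^{-\theta\eps}\sum_{t=1}^n\sum_{\sigma=\pm1}\tr\exp\Big(\sigma\theta\sum_{i\le\min(j,t)}Y_{t,i}+\theta^2R\sum_{j<i\le t}X_{t,i}\Big)\\
&+\frac{|\{i\le j:w_i>0\}|+\sum_{i>j}p_i}{2\sum_ip_i}.
\end{align*}
Initially, $\Phi_0\le2n(d+1)e^{-\eps^2/(4R)}+\frac12\le\frac34$. For a fixed symmetric $B$ and a random symmetric $Y$, Lieb's theorem gives $\E\tr e^{B+Y}\le\tr e^{B+\log\E e^Y}$~\cite{Tro12}. So some choice of $w_{j+1}$ does not increase $\Phi$. Evaluating the choices within $1/(10n)$ takes polynomial time, and taking the smaller estimate at each step ensures $\Phi_n<1$. At the end, fewer than $2\sum_ip_i$ weights are nonzero, and $\lVert\sum_{i\le t}Y_{t,i}\rVert_2\le\eps$ for all $t$.

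Fix $t$ and let $F=\sum_{i\le t}(w_i-1)a_i^\top a_i$. We have shown that $-\eps G_t\preceq F\preceq\eps G_t$ and $|\tr F(I-P_t)|\le2\eps k\lambda_t$. For $k=d$, this is the spectral guarantee. In general, let $c=\norm{\A_t(I-P)}_F^2\ge k\lambda_t$, and let $\Pi$ project onto the sum of the ranges of $P$ and $P_t$. Write
\[I-P=(I-P_t)+(\Pi-P)-(\Pi-P_t).\]
Each of $\Pi-P$ and $\Pi-P_t$ is a projection $Q$ of rank at most $k$ with $\tr G_tQ\le c+k\lambda_t\le2c$. Therefore $|\tr F(I-P)|\le6\eps c$.
\end{proof}

Applying the spectral case to the rows $a_i^{\otimes p/2}$ gives deterministic online coresets for every even $p$.

\end{document}
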